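# Spherical integrals of every rank, with optimal error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Husson and Ko computed the logarithm of an $N$-dimensional spherical integral of rank $k=o(N)$ up to an error $o(kN)$. We compute it up to an error $O(k\ln N)$, for every rank $1\le k\le N$, every $\beta>0$ and arbitrary matrices. The answer is an explicit regularized optimal transport functional of the two spectral measures. No formula independent of $\beta$ has an error of smaller order. At full rank this gives a rate of convergence in the Guionnet–Zeitouni theorem, and a formula for the limit that is valid for singular measures. We also show that the Husson–Ko sum of rank-one terms has error $O(k^2\ln(N/k))$ for bounded matrices, and that this order is attained.

## 1. Introduction

Let $A,D$ be $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. Let $\lambda_1\ge\dots\ge\lambda_N$ and $\theta_1\ge\dots\ge\theta_N$ be their eigenvalues, and $\mu_A,\mu_D$ their empirical spectral measures. Put
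$$F_\beta(A,D)=\frac2\beta\ln\int\exp\Big(\frac{\beta N}{2}\operatorname{Tr}(AUDU^*)\Big)\,dU,$$
where $dU$ is Haar probability measure on the orthogonal or unitary group. Section 2 recalls the standard extension to all $\beta>0$. Write $S=\{i:\theta_i\ne0\}$ and $k=|S|=\operatorname{rank}D$.

### Previous results

If $\theta(\lambda-s)\ge0$ on the support of a probability measure $\mu$, set
$$J(\theta,\lambda,\mu)=\theta\lambda+\inf_{u>0}\Big\{u-1-\int\ln\big(u+\theta(\lambda-s)\big)\,d\mu(s)\Big\}.\tag{1}$$
This is the rank-one limit of Guionnet and Maïda [GM]; their variable is $v=\lambda+u/\theta$. Collins and Śniady [CS] treated rank $o(N)$ without outliers, and Guionnet and Husson [GH] treated fixed rank.

The strongest result at sublinear rank is that of Husson and Ko [HK]. If $\|A\|,\|D\|$ stay bounded, $\mu_A\to\mu$ and $k=o(N)$, then for $\beta=1,2$,
$$F_\beta(A,D)=N\sum_{i\in S}J(\theta_i,\lambda_i,\mu)+o(kN).\tag{2}$$
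Here $\lambda_i$ is replaced by the relevant edge of $\operatorname{supp}\mu$ if it falls short of that edge.

At extensive rank, Guionnet and Zeitouni [GZ] proved that $N^{-2}F_\beta$ converges for bounded matrices whose spectral measures converge. The limit is given by Matytsin's hydrodynamic variational problem [M, G]; see [BGH, HM] for extensions. These results give no rate. Matytsin's formula also requires finite logarithmic energies, and Maillard and Mourrat [MM] note that no formula is known otherwise.

Finer expansions exist in perturbative settings with small $\|A\|\|D\|$, for example at rank one [H] and for the unitary group [GN].

### New results

Let $\pi$ be a probability measure on $\mathbb R^2$, and let $(X,Y)$, $(X',Y')$ be independent with law $\pi$. Let $\mathbb P$ be the law of $(X,Y,X',Y')$ and $\mathbb Q$ the law of $(X,Y',X',Y)$. Define
$$\mathcal H(\pi)=1-\int\sqrt{d\mathbb P\,d\mathbb Q},$$
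their squared Hellinger distance. For finitely supported $\pi$,
$$\mathcal H(\pi)=1-\sum_{i,i',j,j'}\sqrt{\pi_{ij}\pi_{i'j'}\pi_{ij'}\pi_{i'j}}.$$
For $\mu,\nu$ with finite second moments, let $\Pi(\mu,\nu)$ be the set of their couplings, and define
$$\mathcal I(\mu,\nu)=\int_0^1\ \sup_{\pi\in\Pi(\mu,\nu)}\Big\{\int xy\,d\pi(x,y)-\frac{\mathcal H(\pi)}{2t}\Big\}\,dt.\tag{3}$$

**Theorem 1.** For every $\beta>0$, every $N$, every $A$, and every $D$ of rank $k$,
$$-\Big(6+\frac2\beta\Big)k\ln(4N)\ \le\ F_\beta(A,D)-N^2\,\mathcal I(\mu_A,\mu_D)\ \le\ 2k\ln(4N).$$

There is no hypothesis on the rank, the norms or the spectra. On the scale $kN$ of (2), the error is $O(\ln N/N)$, uniformly in $k$.

Write $m_2$ for the second moment and $d_2$ for the quadratic Wasserstein distance.

**Corollary 2.** For all $\mu,\nu$ with finite second moments,
$$\Big|\frac{F_\beta(A,D)}{N^2}-\mathcal I(\mu,\nu)\Big|\le\Big(6+\frac2\beta\Big)\frac{\ln (4N)}{N}+d_2(\mu_A,\mu)\sqrt{m_2(\mu_D)}+d_2(\mu_D,\nu)\sqrt{m_2(\mu)}.$$
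In particular, the Guionnet–Zeitouni limit equals (3) for all compactly supported measures, including those with atoms.

For example, take $\mu=\frac12(\delta_1+\delta_{-1})$ and $\nu=\frac12(\delta_c+\delta_{-c})$. Then (3) equals $c^2/2$ for $0\le c\le\frac12$, and $c-\frac14\ln(2c)-\frac38$ for $c\ge\frac12$. This is half the Gross–Witten–Wadia free energy.

We also determine the accuracy of the sum in (2). In the next two statements $C$ is an absolute constant.

**Theorem 3.** Suppose $1\le k\le N/2$, and let $\mu^\circ=\frac1{N-k}\sum_{j\notin S}\delta_{\lambda_j}$. For every $\beta>0$,
$$\Big|F_\beta(A,D)-N\sum_{i\in S}J(\theta_i,\lambda_i,\mu^\circ)\Big|\le C\Big(1+\frac1\beta\Big)k^2L,\qquad L=\ln\Big(\frac Nk\big(2+\|A\|\|D\|\big)\Big).$$

This contains (2). Under the hypotheses of (2), $k^2L=o(kN)$ and $\mu^\circ\to\mu$. Restricting $u$ to $[\varepsilon,1]$ in (1) changes $J$ by at most $\varepsilon$. Hence $J$ is uniformly continuous on bounded admissible triples, for the weak topology on measures, and $\mu^\circ$ may be replaced by $\mu$.

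**Proposition 4 (optimality).**

(a) For every $1\le k\le N$ there are diagonal $A,D$, with $D$ of rank $k$, such that
$$F_2(A,D)-F_1(A,D)\ge\tfrac12k\ln N-Ck.$$

(b) If $A$ is a projection of rank $k\le N/4$ and $D=2A$, then
$$F_\beta(A,D)-N\sum_{i\in S}J(\theta_i,\lambda_i,\mu^\circ)\ge\tfrac12k^2\ln(N/k)-4k^2-(6+2/\beta)k\ln(4N).$$

By (a), no formula common to $\beta=1$ and $\beta=2$ improves the order of the error in Theorem 1, at any rank. We do not claim optimality for $\beta=2$ alone. By (b), the order in Theorem 3 is attained whenever $k\to\infty$ and $N/k\to\infty$.

### Method

We first compare $F_\beta$ with a quantity $W$ that does not depend on $\beta$, built from the random transposition walk (Section 3). We then prove an exact identity linking $\beta=1$ in dimension $2N$ to $\beta=4$ in dimension $N$ (Section 4). It shows that $W/N^2$ barely changes when every eigenvalue is repeated twice. Repeating the eigenvalues indefinitely produces (3) (Section 5).

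The differential equation (6) below is classical. Its Markov chain interpretation is developed in [JJLW]. Lemma 6 adapts to singular arguments the strategy of Rösler and de Jeu [RdJ], in which an asymptotic constant is identified by a Gaussian integral.

## 2. The Dunkl kernel

Fix $\kappa>0$, and let $\tau_{ij}$ exchange coordinates $i$ and $j$. The Dunkl operators on $\mathbb R^N$ and their Laplacian $\Delta_\kappa=\sum_iT_i^2$ are
$$T_if=\partial_if+\kappa\sum_{j\ne i}\frac{f-f\circ\tau_{ij}}{a_i-a_j},$$
$$\Delta_\kappa f=\Delta f+2\kappa\sum_{i<j}\Big[\frac{\partial_if-\partial_jf}{a_i-a_j}-\frac{f-f\circ\tau_{ij}}{(a_i-a_j)^2}\Big].\tag{4}$$
We use the following standard facts [R2]; (E2) is from [R1].

**(E1)** There is an entire function $E_\kappa(a,x)$ with $T_iE_\kappa(\cdot,x)=x_iE_\kappa(\cdot,x)$ and $E_\kappa(0,x)=1$. It satisfies $E_\kappa(ta,x)=E_\kappa(a,tx)$, and $E_\kappa(a,x)=E_\kappa(x,a)=E_\kappa(\sigma a,\sigma x)$ for $\sigma\in S_N$.

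**(E2)** For real $x$, $E_\kappa(a,x)=\int e^{\langle a,\xi\rangle}d\rho_x(\xi)$, where $\rho_x$ is a probability measure on the convex hull of $S_Nx$.

**(E3)** Let $w_\kappa(b)=\prod_{i<j}|b_i-b_j|^{2\kappa}$. For every polynomial $p$,
$$\int p(b)E_\kappa(b,a)e^{-|b|^2/2}w_\kappa(b)\,db=Z_Ne^{|a|^2/2}(e^{\Delta_\kappa/2}p)(a),\qquad Z_N=(2\pi)^{N/2}\prod_{j=1}^N\frac{\Gamma(1+j\kappa)}{\Gamma(1+\kappa)}.$$

The multivariate Bessel function is $B_\kappa(a,x)=\frac1{N!}\sum_\sigma E_\kappa(a,\sigma x)$. For $\kappa=\frac12,1,2$ it equals $\int e^{\operatorname{Re}\operatorname{Tr}(\operatorname{diag}(a)U\operatorname{diag}(x)U^*)}dU$ over the orthogonal, unitary and symplectic group respectively (see [HM, §2]). For all $\beta>0$ we therefore set
$$F_\beta(A,D)=\kappa^{-1}\ln B_\kappa(\lambda,\kappa N\theta),\qquad\kappa=\beta/2.$$

Suppose $\Phi$ is the Laplace transform of a compactly supported probability measure and $\Delta_\kappa\Phi=\ell\Phi$. Its homogeneous parts satisfy $|\Phi_n(b)|\le(C|b|)^n/n!$ and $\Delta_\kappa\Phi_n=\ell\Phi_{n-2}$. Summing (E3) over them gives
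$$\int\Phi(b)E_\kappa(b,a)e^{-|b|^2/2}w_\kappa(b)\,db=Z_Ne^{(|a|^2+\ell)/2}\Phi(a).\tag{5}$$

## 3. Removing the dependence on β

In this section $a,x\in\mathbb R^N$ are nonincreasing, and $x$ has at most $k$ nonzero entries. Let $\mathcal X=S_Nx$, so that $|\mathcal X|\le N^k$.

Write $y\sim z$ if $y\ne z$ and they differ by a transposition. This makes $\mathcal X$ a connected regular graph of degree $d=\#\{(i,j):x_i>x_j\}\le N^2/2$. Define
$$V(y)=\langle a,y\rangle,\qquad(H_tf)(y)=(tV(y)-d)f(y)+\sum_{z\sim y}f(z).$$
The function $V$ is maximal at $x$. Let $\Lambda(t)$ be the largest eigenvalue of the symmetric operator $H_t$. Since $|\Lambda(t)|\le t\max|V|$, we can define
$$W(a,x)=\int_0^1\Lambda(t)\,\frac{dt}t.$$

Put $f_t(y)=E_\kappa(ta,\kappa y)>0$. Multiplying the $i$-th equation in (E1) by the $i$-th coordinate and summing gives
$$t\,\partial_tf_t=\kappa H_tf_t,\qquad f_0\equiv1.\tag{6}$$
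If $x$ is constant, Lemma 5 and Proposition 7 are trivial, so we assume it is not.

**Lemma 5.** For all $t\ge0$ and $y\in\mathcal X$, we have $f_t(y)\le N^{2k}f_t(x)$.

*Proof.* By (E2), $\partial_tf_t\le\kappa V(x)f_t$. So (6) gives, for every $y$,
$$\sum_{z\sim y}f_t(z)\le\big(d+t(V(x)-V(y))\big)f_t(y).\tag{7}$$

Fix $t_1>0$, and let $(t,y)$ maximize $f_t(y)/f_t(x)$ on $[0,t_1]\times\mathcal X$. We may assume $t>0$. Then $\partial_t\ln f_t(y)\ge\partial_t\ln f_t(x)$. Since $y$ maximizes $f_t$, (6) gives $t\partial_t\ln f_t(y)\le\kappa tV(y)$. It also gives $t\partial_t\ln f_t(x)\ge\kappa(tV(x)-d)$. Hence
$$t(V(x)-V(y))\le d.$$

We can sort $y$ into $x$ by at most $k$ transpositions, none of which decreases $V$. First put the positive entries in place, starting with the largest. Then put the negative entries in place, starting with the smallest. By (7), each step $y'\to y''$ satisfies $f_t(y')\le2d\,f_t(y'')$. Thus $f_t(y)\le(2d)^kf_t(x)$. ∎

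Let $m_1,\dots,m_r$ be the multiplicities of the entries of $x$. On $\mathcal C=\{a_1>\dots>a_N\}$ define
$$P(a)=\langle a,x\rangle-\sum_{x_i>x_j}\ln\big((a_i-a_j)(x_i-x_j)\big),\qquad G(a)=E_\kappa(a,\kappa x)e^{-\kappa P(a)}.$$
For nonincreasing $a$, let $g(a)=\min\{a_i-a_j:x_i>x_j\}$.

**Lemma 6.** Let $\gamma_\kappa=\kappa^{-\kappa d}Z_N/\prod_lZ_{m_l}$. Then $G\le\gamma_\kappa$ on $\mathcal C$. As $g(a)\to\infty$,
$$G(a)\to\gamma_\kappa,\qquad\frac{B_\kappa(a,\kappa x)}{E_\kappa(a,\kappa x)}\to\frac1{|\mathcal X|}.$$

*Proof.* In this proof $C$ may depend on $N,\kappa,x$, but not on $a$.

Let $y\ne x$. Summation by parts gives
$$V(x)-V(y)=\sum_{l<N}(a_l-a_{l+1})\sum_{i\le l}(x_i-y_i)\ge g(a)g(x).$$
Indeed, all inner sums are nonnegative, and one with $x_l>x_{l+1}$ is at least $g(x)$. By (6) and Lemma 5, the ratio $r_t(y)=f_t(y)/f_t(x)\le N^{2k}$ satisfies
$$\partial_tr_t\le-\kappa g(a)g(x)\,r_t+C\qquad(\tfrac12\le t\le1).$$
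Therefore $r_1(y)\le C/g(a)$, which proves the last assertion.

By (E1),
$$\partial_i\ln G(a)=\kappa\sum_{j:\,x_j\ne x_i}\frac{r_1(\tau_{ij}x)}{a_i-a_j}.$$
Hence $|\nabla\ln G|\le C/g(a)^2$ and $\langle x,\nabla\ln G\rangle\ge0$. Since $g(a+sx)\ge g(a)+sg(x)$, the function $s\mapsto G(a+sx)$ increases to a finite limit $\gamma$, and
$$0\le\ln\gamma-\ln G(a)\le C/g(a).$$
The gradient bound on the segment from $a+sx$ to $a'+sx$ shows that $\gamma$ does not depend on $a$.

To find $\gamma$, apply (5) to $\Phi=B_\kappa(\cdot,sx)$ at the point $0$. Restrict the integral to $\mathcal C$ by symmetry, and write $b=sx+\xi$. This gives
$$Z_N=N!\,\kappa^{\kappa d}\int_{b\in\mathcal C}\frac{B_\kappa(b,sx)}{E_\kappa(b,sx)}\,G\Big(\frac{sb}\kappa\Big)e^{-|\xi|^2/2}\prod_{\substack{i<j\\x_i=x_j}}(\xi_i-\xi_j)^{2\kappa}\prod_{x_i>x_j}\Big(1+\frac{\xi_i-\xi_j}{s(x_i-x_j)}\Big)^\kappa d\xi.$$
The first two factors of the integrand are bounded by $N^{2k}$ and $\gamma$. Letting $s\to\infty$, dominated convergence yields
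$$Z_N=N!\,\kappa^{\kappa d}\frac{\gamma}{|\mathcal X|}\prod_l\frac{Z_{m_l}}{m_l!}.$$
Since $|\mathcal X|=N!/\prod_l m_l!$, we get $\gamma=\gamma_\kappa$. ∎

Let $h(z)=\ln\Gamma(1+z)-z\ln z+z$. This function is increasing, because $(\ln\Gamma)'(1+z)>\ln z$. By Stirling's formula, $h(z)=\frac12\ln(2\pi z)+O(1/z)$. Since $\sum_{j\le N}j-\sum_l\sum_{j\le m_l}j=d$, we have
$$\ln\gamma_\kappa=\kappa c_0+\sigma_\kappa,\qquad\sigma_\kappa=\sum_{j\le N}h(j\kappa)-\sum_l\sum_{j\le m_l}h(j\kappa)\ge0.\tag{8}$$
Here $c_0$ does not depend on $\kappa$, and $\sigma_\kappa=o(\kappa)$ as $\kappa\to\infty$.

**Proposition 7.** Let $\|\cdot\|_2$ be the norm for counting measure on $\mathcal X$, and $W=W(a,x)$. For every $\kappa>0$,
$$e^{\kappa W}\le\|f_1\|_2\le|\mathcal X|^{1/2}e^{\kappa W}.\tag{9}$$
Consequently,
$$\kappa W-k\ln N\le\ln B_\kappa(a,\kappa x)\le\kappa W.\tag{10}$$

*Proof.* By continuity we may take $a\in\mathcal C$.

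We first show that $W(a,x)\le P(a)+c_0$. Let $\psi_t>0$ be the Perron eigenvector of $H_t$, normalized to have sum one. It is smooth in $t$, so $|\partial_t\psi_t|\le C\psi_t$ on $[0,1]$, with $C$ independent of $\kappa$. By (6) and positivity,
$$\partial_t\ln\langle\psi_t,f_t\rangle\ge\kappa\Lambda(t)/t-C.$$
Integrating, and using Lemmas 5 and 6,
$$\kappa W-C\le\ln\max f_1\le2k\ln N+\kappa(P(a)+c_0)+\sigma_\kappa.$$
Divide by $\kappa$ and let $\kappa\to\infty$ to get the claim.

Now fix $\kappa$, and put $\varrho(t)=\ln\|f_t\|_2-\kappa W(ta,x)$. By (6),
$$t\varrho'(t)=\kappa\Big(\frac{\langle f_t,H_tf_t\rangle}{\|f_t\|_2^2}-\Lambda(t)\Big)\le0.$$
We have $\varrho(0)=\frac12\ln|\mathcal X|$. By the claim applied to $ta$, and by Lemma 6,
$$\varrho(t)\ge\ln G(ta)-\kappa c_0\longrightarrow\sigma_\kappa\ge0\qquad(t\to\infty).$$
Hence $0\le\varrho(1)\le\frac12\ln|\mathcal X|$, which is (9).

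Finally, $B_\kappa(a,\kappa x)$ is the average of $f_1$. It therefore lies between $|\mathcal X|^{-1}\|f_1\|_2$ and $|\mathcal X|^{-1/2}\|f_1\|_2$, and (10) follows. ∎

## 4. Doubling the dimension

For $a\in\mathbb R^N$ write $\hat a=(a_1,a_1,\dots,a_N,a_N)\in\mathbb R^{2N}$.

**Proposition 8.** For all $a,x\in\mathbb R^N$, with $\mathcal X=S_Nx$,
$$\frac1{|\mathcal X|}\sum_{y\in\mathcal X}E_{1/2}(\hat a,\hat y)=B_2(a,2x).$$
The kernel on the left is in dimension $2N$, and the Bessel function on the right is in dimension $N$.

*Proof.* Label the coordinates of $\mathbb R^{2N}$ by $1,1',\dots,N,N'$. Put
$$\Psi(b)=\frac1{|\mathcal X|}\sum_{y\in\mathcal X}E_{1/2}(b,\hat y),\qquad\Phi(a)=\Psi(\hat a).$$
The function $\Psi$ is invariant under exchanges within a pair $\{i,i'\}$ and under permutations of the pairs. In particular $\Phi$ is symmetric. By (E1),
$$(T_i-T_{i'})\Psi=0,\qquad\Delta_{1/2}\Psi=2|x|^2\Psi.\tag{11}$$

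*Step 1: $\Delta_2\Phi=|2x|^2\Phi$.* It suffices to treat $a$ with distinct entries. Define
$$q_i=\tfrac12(\partial_i-\partial_{i'})^2\Psi(\hat a),\qquad\Psi_{ij}=\Psi(\tau_{ij}\hat a).$$
At $b=\hat a+\varepsilon(e_i-e_{i'})$ we have $(\partial_i-\partial_{i'})\Psi(b)=2\varepsilon q_i+O(\varepsilon^2)$.

Let $\alpha\in\{j,j'\}$ with $j\ne i$. In both $\tau_{i\alpha}b$ and $\tau_{i'\alpha}b$, the two altered pairs are $\{a_i+\varepsilon,a_j\}$ and $\{a_i-\varepsilon,a_j\}$. So $\Psi$ takes the same value at these two points. The first equation of (11) at $b$ therefore reads
$$2\varepsilon q_i+\sum_{j\ne i}\big(\Phi(a)-\Psi_{ij}+O(\varepsilon)\big)\Big(\frac1{a_i-a_j+\varepsilon}-\frac1{a_i-a_j-\varepsilon}\Big)=O(\varepsilon^2).$$
Thus
$$q_i=\sum_{j\ne i}\frac{\Phi(a)-\Psi_{ij}}{(a_i-a_j)^2}.\tag{12}$$

Now evaluate $\Delta_{1/2}\Psi$ at $\hat a$, using (4) and continuity. There are four contributions.

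- The Euclidean Laplacian gives $\frac12\Delta\Phi+\sum_iq_i$.
- The first-order terms within pairs give $\sum_iq_i$.
- The first-order terms between pairs give $2\sum_{i<j}(\partial_i\Phi-\partial_j\Phi)/(a_i-a_j)$.
- The difference terms give $-4\sum_{i<j}(\Phi-\Psi_{ij})/(a_i-a_j)^2$, which equals $-2\sum_iq_i$ by (12).

The $q_i$ cancel, and the total is $\frac12\Delta_2\Phi$. The second equation of (11) completes Step 1.

*Step 2: identification of $\Phi$.* Write $b^\downarrow$ for the nonincreasing rearrangement of $b$. By (E2), $\Phi$ is the Laplace transform of a compactly supported probability measure, and $\Phi(b)\le e^{\langle b^\downarrow,2x^\downarrow\rangle}$.

Apply (5), with $\kappa=2$, to $\Phi(s\,\cdot)$ at the point $a/s$. Symmetrizing in $b$ gives
$$e^{|a|^2/(2s^2)}\Phi(a)=\int B_2(b/s,a)\,p_s(b)\,db,\qquad p_s(b)=Z_N^{-1}\Phi(sb)e^{-|b|^2/2-2s^2|x|^2}w_2(b).$$
Taking $a=0$ shows that $p_s$ is a probability density. Moreover,
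$$p_s(b)\le Z_N^{-1}e^{-|b^\downarrow-2sx^\downarrow|^2/2}w_2(b),\qquad B_2(b/s,a)\le e^{|a||b|/s}.$$
So the region $|b^\downarrow-2sx^\downarrow|>\sqrt s$ contributes $o(1)$ as $s\to\infty$. On its complement, $B_2(b/s,a)\to B_2(2x,a)$ uniformly. Hence $\Phi(a)=B_2(a,2x)$. ∎

**Proposition 9.** If $a,x$ are nonincreasing and $x$ has at most $k$ nonzero entries, then
$$-k\ln(2N)\le\tfrac14W(\hat a,2\hat x)-W(a,x)\le3k\ln(2N).$$

*Proof.* Put $\widehat W=\frac14W(\hat a,2\hat x)$, $\ell=k\ln(2N)$, and $E^*=\max\{E_{1/2}(\hat a,z):z\in S_{2N}\hat x\}$. This orbit has at most $e^{2\ell}$ elements. So (9), in dimension $2N$ with $\kappa=\frac12$, gives
$$|\ln E^*-2\widehat W|\le\ell.$$
Lemma 5 in dimension $2N$ gives $E_{1/2}(\hat a,\hat x)\ge e^{-4\ell}E^*$. Since $|\mathcal X|\le e^\ell$, Proposition 8 gives
$$\ln E^*-5\ell\le\ln B_2(a,2x)\le\ln E^*.$$
Finally, (10) with $\kappa=2$ gives
$$2W(a,x)-\ell\le\ln B_2(a,2x)\le2W(a,x).$$
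Together these yield $-2\ell\le2\widehat W-2W(a,x)\le6\ell$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Let $\lambda^{(m)},\theta^{(m)}\in\mathbb R^{mN}$ be obtained by repeating every entry of $\lambda,\theta$ exactly $m$ times.

**Lemma 10.** Fix $\lambda,\theta$, and put $M=mN$. As $m\to\infty$,
$$M^{-2}W(\lambda^{(m)},M\theta^{(m)})\to\mathcal I(\mu_A,\mu_D).$$

*Proof.* Write $\mu_A=\sum_i\mu_i\delta_{\alpha_i}$ and $\mu_D=\sum_j\nu_j\delta_{\vartheta_j}$, with distinct atoms. To a rearrangement $y$ of $M\theta^{(m)}$ attach the table
$$n_{ij}=\#\{l:\lambda^{(m)}_l=\alpha_i,\ y_l=M\vartheta_j\}.$$
The tables are exactly the nonnegative integer matrices with margins $M\mu_i$ and $M\nu_j$. They index the orbits of the stabilizer of $\lambda^{(m)}$. The Perron vector of $H_t$ is invariant under that stabilizer. So we may compute $\Lambda(t)$ in the orthonormal basis of normalized indicators of these orbits.

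A transposition that changes the table makes a move
$$n\mapsto n-e_{ij}-e_{i'j'}+e_{ij'}+e_{i'j}\qquad(i<i',\ j\ne j').$$
This move is made by $n_{ij}n_{i'j'}$ transpositions, and its reverse by $(n_{ij'}+1)(n_{i'j}+1)$. In our basis, the corresponding entry of $H_t$ is the geometric mean of these two numbers. The diagonal entry at $n$ is
$$tM\sum_{i,j}n_{ij}\alpha_i\vartheta_j-\sum_{i<i',\,j\ne j'}n_{ij}n_{i'j'}.$$
Hence the row sum at $n$ is $M^2\varphi_t(n/M)+O(M^{3/2})$, uniformly in $n$, where
$$\varphi_t(\pi)=t\sum_{i,j}\pi_{ij}\alpha_i\vartheta_j-\tfrac12\mathcal H(\pi).$$

The off-diagonal entries are nonnegative, so $\Lambda(t)$ is at most the largest row sum. Thus $\limsup M^{-2}\Lambda(t)\le\max\varphi_t$, the maximum being over couplings.

Conversely, fix a coupling $\pi$ with positive entries and a small $\varepsilon>0$. Use the test vector with coordinate $1$ at the tables satisfying $|n/M-\pi|\le\varepsilon$, and $0$ elsewhere. These tables are the lattice points of a ball of radius $\varepsilon M$ in an affine space of fixed dimension. So all but a fraction $o(1)$ of them have all their neighbours in the ball. Each row has boundedly many nonzero entries, each $O(M^2)$. The Rayleigh quotient is therefore at least
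$$M^2\Big(\min_{|\pi'-\pi|\le\varepsilon}\varphi_t(\pi')-o(1)\Big).$$
Positive couplings are dense and $\varphi_t$ is continuous, so $M^{-2}\Lambda(t)\to\max\varphi_t$.

Since $|M^{-2}\Lambda(t)/t|\le\|A\|\|D\|$, dominated convergence finishes the proof. ∎

**Proof of Theorem 1.** Let $W_j=4^{-j}W(\lambda^{(2^j)},2^jN\theta^{(2^j)})$. Proposition 9, in dimension $2^jN$ and rank $2^jk$, gives
$$-2^{-j}k\ln(2^{j+1}N)\le W_{j+1}-W_j\le3\cdot2^{-j}k\ln(2^{j+1}N).$$
We have $\sum_{j\ge0}2^{-j}\ln(2^{j+1}N)=2\ln(4N)$, and $W_j\to N^2\mathcal I(\mu_A,\mu_D)$ by Lemma 10. Therefore
$$-2k\ln(4N)\le N^2\mathcal I(\mu_A,\mu_D)-W_0\le6k\ln(4N).$$
By (10), $W_0-\frac2\beta k\ln N\le F_\beta(A,D)\le W_0$. The theorem follows. ∎

**Proof of Corollary 2.** Take the Markov kernel of an optimal coupling from $\mu$ to another measure $\mu'$. Applying it to the first coordinate maps $\pi\in\Pi(\mu,\nu)$ to some $\pi'\in\Pi(\mu',\nu)$. The laws $\mathbb P,\mathbb Q$ are transformed by a common kernel, so $\mathcal H(\pi')\le\mathcal H(\pi)$ by the data processing inequality.

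By Cauchy–Schwarz, $\int xy\,d\pi$ changes by at most $d_2(\mu,\mu')\sqrt{m_2(\nu)}$. Exchanging the roles of $\mu$ and $\mu'$, we get
$$|\mathcal I(\mu,\nu)-\mathcal I(\mu',\nu)|\le d_2(\mu,\mu')\sqrt{m_2(\nu)}.$$
The same holds in the second argument. Now apply Theorem 1 with $k\le N$. ∎

## 6. Proof of Theorem 3

Put $R=\max(1,\|A\|\|D\|)^{1/2}$. Replacing $(A,D)$ by $(sA,D/s)$, we may assume $\|A\|,\|D\|\le R$. Note that $L\ge1$, $\ln(NR^2/k)\le L$ and $\ln N\le kL$.

Let $a=\lambda$, $x=N\theta$ and $J_i=J(\theta_i,\lambda_i,\mu^\circ)$. By (10), it suffices to prove
$$\Big|W(a,x)-N\sum_{i\in S}J_i\Big|\le Ck^2L.\tag{13}$$

Let $\Omega$ be the complement of $S$. It is an interval of $n=N-k$ indices. For $i\in S$ and $j\in\Omega$, put $c_{ij}=x_i(a_i-a_j)\in[0,2NR^2]$. For weights $\omega_j\ge0$ of total mass at most $N$, define
$$\mathcal J_i(\omega,t)=tx_ia_i+\inf_{u>0}\Big\{u-N-\sum_{j\in\Omega}\omega_j\ln\frac{u+tc_{ij}}N\Big\}.$$
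For $\omega\equiv N/n$ and $t=1$, this equals $NJ_i$.

The $u$-derivative of the expression in braces is at most $1$, and is nonnegative for $u\ge N$. Restricting to $u\in[k,N]$ therefore changes the infimum by at most $k$. On that range, for $t=1$, every logarithm has absolute value at most $L$. Hence
$$|\mathcal J_i(\mathbf 1_{\Omega'},1)-NJ_i|\le3kL\qquad\text{whenever }\Omega'\subset\Omega,\ |\Omega\setminus\Omega'|\le k.\tag{14}$$

### Lower bound

Obtain $\Omega_i$ from $\Omega$ by deleting $k$ indices with the smallest $c_{ij}$. Write $\mathcal J_i(t)=\mathcal J_i(\mathbf 1_{\Omega_i},t)$. Its minimizer $u_i=u_i(t)$ is the positive root of
$$\sum_{j\in\Omega_i}\frac1{u+tc_{ij}}=1$$
if there is one, and is $0$ otherwise. Substituting $u=tv$ and differentiating the infimum gives
$$t\mathcal J_i'(t)=tx_ia_i+u_i-(N-2k).\tag{15}$$

View the nonzero entries of $x$ as labelled particles, so that a configuration is an injection $\sigma:S\to\{1,\dots,N\}$. The Perron vector of $H_t$ lifts to a positive eigenvector of the corresponding operator on labelled configurations. So that operator also has top eigenvalue $\Lambda(t)$. Its graph has degree at most $kN$.

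Take the test function $\phi(\sigma)=\prod_{i\in S}\phi_i(\sigma(i))$, where
$$\phi_i(j)=\mathbf 1_{\{j=i\}}\ \text{ if }u_i=0,\qquad\phi_i(j)=\frac{\mathbf 1_\Omega(j)}{u_i+tc_{ij}}\ \text{ if }u_i>0.$$
It is not identically zero, since $n\ge k$. At most $k$ sites are occupied. So if $u_i>0$, the sum of $\phi_i$ over the vacant sites is at least $\sum_{j\in\Omega_i}\phi_i(j)=1$.

Among the neighbours of $\sigma$, keep only those reached by moving such a particle to a vacant site. Wherever $\phi(\sigma)>0$, this gives
$$\frac{H_t\phi(\sigma)}{\phi(\sigma)}\ge\sum_{i\in S}tx_ia_{\sigma(i)}+\sum_{i:\,u_i>0}(u_i+tc_{i\sigma(i)})-kN=\sum_{i\in S}(tx_ia_i+u_i)-kN.$$
By the Rayleigh principle and (15), $\Lambda(t)\ge\sum_it\mathcal J_i'(t)-2k^2$.

Let $t_0=k/(NR^2)$. Since $|\Lambda(t)|\le tkNR^2$, the interval $[0,t_0]$ contributes at least $-k^2$ to $W$. Taking $u=N$ shows that $\mathcal J_i(t_0)\le k$. Integrating over $[t_0,1]$ and using (14), we obtain
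$$W(a,x)\ge\sum_{i\in S}\mathcal J_i(1)-2k^2-2k^2L\ge N\sum_{i\in S}J_i-7k^2L.$$

### Upper bound

By (10), $W(a,x)\le\ln B_1(a,x)+k\ln N$. For strictly decreasing $a,x$, the Harish-Chandra–Itzykson–Zuber formula is
$$B_1(a,x)=\frac{\det K\ \prod_{j=0}^{N-1}j!}{\prod_{i<j}(a_i-a_j)(x_i-x_j)},\qquad K=(e^{a_ix_j})_{i,j}.$$
The matrix $K$ is totally positive. Its principal minors therefore satisfy Koteljanskii's inequality [FJ, Chapter 6]:
$$\det K[I\cup I']\,\det K[I\cap I']\le\det K[I]\,\det K[I'].$$
By induction, $\det K\cdot(\det K[\Omega])^{k-1}\le\prod_{i\in S}\det K[\Omega\cup\{i\}]$.

Let $B^{(i)}$ denote $B_1$ in dimension $n+1$, evaluated at the restrictions of $a,x$ to $\Omega\cup\{i\}$. Rewrite each determinant as an integral, cancel the common Vandermonde factors, and pass by continuity to our $a,x$, for which $x|_\Omega=0$. Since $\prod_{j=0}^{k-1}\frac{(n+j)!}{n!}\le N^{k(k-1)/2}$, we obtain
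$$B_1(a,x)\prod_{\substack{i<j\\i,j\in S}}(\lambda_i-\lambda_j)(\theta_i-\theta_j)\le\prod_{i\in S}B^{(i)}.\tag{16}$$

We apply (16) after separating the eigenvalues. Let $\delta=1/(NR)$. For each $i\in S$, add $\operatorname{sign}(\theta_i)\operatorname{dist}(i,\Omega)\,\delta$ to both $\lambda_i$ and $\theta_i$. This preserves the orderings, and each displacement is at most $k\delta\le R$.

The exponent $N\operatorname{Tr}(AUDU^*)$ then changes by at most $3NRk^2\delta=3k^2$. The exponent in each $B^{(i)}$ changes by at most $3k$. After the change, the product over pairs in (16) is at least
$$\prod_{1\le i<j\le k}\big((j-i)\delta\big)^2\ge\Big(\frac{k\delta}{2e}\Big)^{k(k-1)}.$$
So the original data satisfy
$$\ln B_1(a,x)\le\sum_{i\in S}\ln B^{(i)}+Ck^2L.\tag{17}$$

Each $B^{(i)}$ is a rank-one integral. The squared moduli of the coordinates of a uniform complex unit vector are uniform on the simplex. Hence, for every $u>0$,
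$$B^{(i)}=e^{x_ia_i}\,n!\int_{w\ge0,\ \sum w_j\le1}e^{-\sum_{j\in\Omega}c_{ij}w_j}\,dw\le e^{x_ia_i+u}\,n!\prod_{j\in\Omega}(u+c_{ij})^{-1}.$$
Since $\ln n!\le n\ln N-n+1+\ln N$, this gives
$$\ln B^{(i)}\le\mathcal J_i(\mathbf 1_\Omega,1)+k+1+\ln N.$$
Together with (14) and (17), this completes the proof of (13). ∎

## 7. Proof of Proposition 4

(a) Let $x$ have $k$ distinct positive entries and $N-k$ zeros, and let $a\in\mathcal C$. Take $A=t\operatorname{diag}(a)$ and $D=\operatorname{diag}(x)/N$. By Lemma 6 and (8),
$$F_{2\kappa}(A,D)-P(ta)\to c_0+\kappa^{-1}(\sigma_\kappa-\ln|\mathcal X|)\qquad(t\to\infty).$$
Here $|\mathcal X|=N!/(N-k)!\ge(N/e)^k$. For $\kappa\in\{\frac12,1\}$,
$$\sigma_\kappa=\sum_{j=N-k+1}^N\big(h(j\kappa)-h(\kappa)\big)=\tfrac12\ln|\mathcal X|+O(k).$$
Hence $F_2-F_1$ tends to $\frac12\ln|\mathcal X|+O(k)$. Taking $t$ large proves (a).

(b) Here $\mu^\circ=\delta_0$ and $J(2,1,\delta_0)=1-\ln2$. Put $\alpha=k/N$. A coupling of $\mu_A$ and $\mu_D$ is determined by its mass $s\in[0,\alpha]$ at $(1,2)$, and
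$$\tfrac12\mathcal H=\eta(s)^2,\qquad\eta(s)=\sqrt{s(1-2\alpha+s)}-\alpha+s.$$
With $c=2t$, formula (3) becomes
$$\mathcal I(\mu_A,\mu_D)=\int_0^2\max_s\{cs-\eta(s)^2\}\,\frac{dc}c.$$
The choice $s=\alpha^2$ shows that the maximum is always nonnegative.

For $c\in[1,2]$, take $s=\alpha$. This range contributes at least $\alpha(1-\ln2)$.

For $c\in[\frac12,1-\sqrt\alpha]$, take $\sqrt s=\alpha/(1-c)$. Then $0\le\eta(s)\le\sqrt s-\alpha+s$, so
$$cs-\eta(s)^2\ge cs-(\sqrt s-\alpha)^2-3s^{3/2}=\frac{\alpha^2c}{1-c}-\frac{3\alpha^3}{(1-c)^3}.$$
This range contributes at least $\alpha^2\ln\frac1{2\sqrt\alpha}-3\alpha^2$.

Therefore
$$N^2\mathcal I(\mu_A,\mu_D)\ge Nk(1-\ln2)+\tfrac12k^2\ln(N/k)-4k^2,$$
and (b) follows from Theorem 1. ∎
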